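\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[The Hodge index inequality on almost complex 4-manifolds]{Symplectic forms and the Hodge index inequality on almost complex 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J$ be a tamed almost complex structure on a closed 4-manifold and let $p=b^+-h_J^-$. When $p>1$, the Hodge index inequality fails for closed positive currents, and it can fail by an arbitrarily large factor. We show that every taming class can be inflated so that the inequality holds up to a factor arbitrarily close to $p$. It follows that every symplectic 4-manifold which is not rational or ruled can be deformed, multiplying its volume by any given $\lambda>1$, to one which admits all ball packings that fill at most the fraction $(1-\lambda^{-1})/b^+$ of the volume. We also answer a question of McDuff about the canonical class in the negative.
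\end{abstract}

\maketitle

\section{Introduction}

This paper is about the cone $\cK^t_J$ of classes of symplectic forms taming an almost complex structure $J$ on a closed 4-manifold $M$. Dr\u{a}ghici, Li and Zhang \cite{DLZ} proved that $H^2(M;\R)=H_J^+\oplus H_J^-$, the summands being represented by $J$-invariant and by $J$-anti-invariant forms, and that $h_J^-=\dim H_J^-$ is at most $b^+-1$ if $J$ is tamed. So the intersection form on $H_J^+$ has positive index
$$p=b^+-h_J^-\geq 1 .$$
On a K\"ahler surface $p=1$. This is the Hodge index theorem, and it gives
\begin{equation}\label{hodge}
[\omega]^2\,[T]^2\leq([\omega]\cdot[T])^2
\end{equation}
for a K\"ahler form $\omega$ and any closed positive current $T$. Donaldson's question \cite{D}, whether a tamed $J$ is always compatible with a symplectic form, has recently been answered affirmatively \cite{O}. But an almost K\"ahler structure need not satisfy (\ref{hodge}), not even up to a constant depending on $M$. We ask what remains of this inequality, and what it says about symplectic forms when $b^+>1$.

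\vspace{0.2cm}

The main result is Theorem \ref{main} in section 2. It holds for every tamed $J$. Given a taming class $a_0$ and a number $V>0$, it produces a taming class $a$ such that $a-a_0$ contains a closed positive current, $a^2=a_0^2+V$, and
$$V\,[T]^2\leq p\,(a\cdot[T])^2$$
for all closed positive currents $T$. For large $V$ this is (\ref{hodge}) up to a factor close to $p$. The factor does not involve the Nijenhuis tensor or any other geometric quantity. The proof has two parts. First we show that negative intersections of positive currents come only from closed $J$-holomorphic curves. Here we adapt the angular estimate and the density splitting of \cite{O}; for earlier work on Siu's decomposition in this setting, see \cite[Appendix B]{TWZZ}. Then we obtain $a$ by minimizing the volume over a suitable convex set of classes.

\vspace{0.2cm}

Section 3 applies this to ball packings. For $b^+=1$, Seiberg--Witten theory provides curves along which one can inflate, and packings are well understood through the work of McDuff--Polterovich \cite{MP}, Biran \cite{Bi} and McDuff \cite{M2}. For $b^+>1$ there are results on tori and K3 surfaces \cite{LMS, EV}. There is also the packing stability theorem \cite{BHO}, which concerns balls smaller than a threshold depending on the symplectic form. Theorem \ref{packing} applies to every closed symplectic 4-manifold which is not rational or ruled. It gives one deformation, of prescribed volume, that admits all packings up to an explicit fraction of the volume, whatever the number and the sizes of the balls. The section ends with the following question from \cite{M2}.

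\begin{question}\label{mcduff}
Suppose that the canonical class $K$ of a minimal symplectic 4-manifold with $b^+>1$ is represented by a symplectic surface whose components all have positive self-intersection. Is $K$ the class of a symplectic form?
\end{question}

Theorem \ref{canonical} shows that the answer is no, even for a connected surface.

Our method changes the cohomology class, and we have little control over the direction of the change. In particular, it does not settle Li's conjecture on the symplectic cone of a K\"ahler surface \cite{Li}. Donaldson's conjectured estimates for the Calabi--Yau equation \cite{D} are not proved here either.

\vspace{0.2cm}

{\bf Convention:} Manifolds are closed and connected, almost complex structures are smooth, and $H_2$ is identified with $H^2$ by Poincar\'e duality. A {\it curve} is the image of a simple $J$-holomorphic map from a closed connected Riemann surface.

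\section{The index inequality for tamed almost complex 4--manifolds}

\subsection{The cones $\cN_J$ and $\cM_J$}

Let $J$ be tamed by a symplectic form. Fix a $J$-Hermitian metric $g$ with fundamental form $F$, which need not be closed. Let $\mathbb P\to M$ be the bundle of complex tangent lines, and identify a line $\ell$ with its unit bivector $e\wedge Je$. A {\it positive current} is a functional on 2-forms of the type
$$T(\alpha)=\int_{\mathbb P}\alpha(\ell)\,d\lambda(x,\ell),$$
where $\lambda$ is a finite positive measure. The image of $\lambda$ on $M$ is denoted by $\mu$. The current is {\it closed} if it vanishes on exact forms, and it then has a class $[T]\in H^2(M;\R)$.

\begin{definition}
$\cN_J$ is the cone of classes of closed positive currents. A class is {\rm nef} if it pairs non-negatively with $\cN_J$. The cone of nef classes in $\cN_J$ is denoted by $\cM_J$.
\end{definition}

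A taming form bounds the mass of a positive current. Hence $\cN_J$ is a closed convex cone, a non-zero closed positive current has a non-zero class, and $\{z\in\cN_J\mid a\cdot z\leq1\}$ is compact for $a\in\cK_J^t$. By Sullivan's duality (\cite{Su}, see also \cite[Section 3]{LZ}),
\begin{equation}\label{duality}
\cK_J^t=\{a\in H^2(M;\R)\mid a\cdot z>0\mbox{ for all }z\in\cN_J\setminus\{0\}\}.
\end{equation}
The decomposition $H_J^+\oplus H_J^-$ of \cite[Theorem 2.3]{DLZ} is orthogonal, and $H_J^-$ is positive definite. Positive currents vanish on anti-invariant forms, so $\cN_J\subset H_J^+$. By (\ref{duality}), the $H_J^+$-component of a taming class is again a taming class.

\subsection{The inequality}
Our main result is

\begin{theorem}\label{main}
Let $J$ be a tamed almost complex structure on a 4-manifold and let $p=b^+-h_J^-$. For every $a_0\in\cK_J^t$ and every $V>0$ there is a class $x\in\cM_J$ such that $a=a_0+x$ lies in $\cK_J^t$, satisfies $a^2=a_0^2+V$, and
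\begin{equation}\label{ineq}
V\,z^2<p\,(a\cdot z)^2\qquad\mbox{for all }z\in\cN_J\setminus\{0\}.
\end{equation}
\end{theorem}

The next two statements explain why both the factor $p$ and the correction $x$ appear.

\begin{prop}
Let $\omega$ be a symplectic form compatible with $J$. Then (\ref{hodge}) holds for all closed positive currents if and only if $h_J^-=b^+-1$.
\end{prop}

\begin{proof}
If $p=1$, then $H_J^+$ is Lorentzian and contains $[\omega]$ and $\cN_J$, so (\ref{hodge}) holds. If $p>1$, there is a closed $J$-invariant form $\beta$ with $[\beta]\cdot[\omega]=0$ and $[\beta]^2>0$. For small $t\neq0$, the form $\omega+t\beta$ defines a closed positive current which violates (\ref{hodge}).
\end{proof}

\begin{example}
Let $(M,g,J_0,\omega)$ be a minimal K\"ahler surface of general type with a non-zero holomorphic 2-form $\Phi$. The forms $\omega_t=\omega+t\,{\rm Re}\,\Phi$, considered in \cite{Dr}, are closed, self-dual and nowhere zero. As in \cite{DLZ}, each is compatible with a $g$-orthogonal almost complex structure $J_t$, which equals $J_0$ along the divisor of $\Phi$. Hence $K\in\cN_{J_t}$. Now $K^2>0$ and $K\cdot[\omega_t]$ is constant, while $[\omega_t]^2\to\infty$. So no constant depending only on $M$ makes (\ref{hodge}) true for all almost K\"ahler structures.
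\end{example}

\subsection{Intersections of positive currents}

Let $d$ be the distance on $M$. For nearby points $x,y$, let $\tau$ be the Levi-Civita parallel transport from $y$ to $x$. The following lemma is a version of the angular estimate in \cite[Section 4]{O}, with a Thom form in place of the heat kernel.

\begin{lemma}\label{thom}
There are constants $c,C>0$ such that, for all closed positive currents $T,T'$ and all small $r$,
$$[T]\cdot[T']\geq c\,r^{-4}\iint_{d<r/2}|\ell-\tau\ell'|^2\,d\lambda\,d\lambda'-C\,r^{-2}(\mu\times\mu')\{d<r\}.$$
\end{lemma}

\begin{proof}
Choose a smooth function $\chi\geq0$, supported in $[0,1)$, positive on $[0,\frac12]$ and constant near $0$, with $\int_{\R^4}\chi(|v|)\,dv=1$. Apply the Mathai--Quillen construction \cite[Section 1.6]{BGV}, with the Gaussian replaced by a compactly supported function. It gives a Thom form on $TM$, supported in $|v|<1$, of the type
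$$U=\chi(|v|)\,{\rm vol}(Dv)+U_2+U_0 .$$
Here $Dv$ is the vertical projection defined by the Levi-Civita connection, and $U_j$ has degree $j$ in $Dv$. Pull $U$ back by the map $(x,y)\mapsto r^{-1}\exp_x^{-1}y$. The result is a closed form $\Theta_r$ on $M\times M$, supported in $\{d<r\}$ and Poincar\'e dual to the diagonal. Thus $[T]\cdot[T']=(T\times T')(\Theta_r)$.

The covariant derivative of $\exp_x^{-1}y$ in the direction $(\xi,\eta)$ is $\tau\eta-\xi+O(d^2)$. Therefore
$$\Theta_r(\ell\times\ell')=r^{-4}\chi(d/r)\,\langle\ell,*\tau\ell'\rangle+O(r^{-2}).$$
The self-dual and anti-self-dual parts of a unit simple bivector both have squared norm $\frac12$, and $\ell^+=\frac12F$ for a complex line. Hence
$$\langle\ell,*\tau\ell'\rangle=\tfrac12|\ell-\tau\ell'|^2-\tfrac14|F_x-\tau F_y|^2\geq\tfrac12|\ell-\tau\ell'|^2-Cd^2 .$$
Integration against $\lambda\times\lambda'$ proves the lemma.
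\end{proof}

Embed $(M,g)$ isometrically in $\R^N$. From now on $B_r(x)$ is a Euclidean ball, $P_\ell$ is the orthogonal projection of $\R^N$ onto $\ell$, and $P_\ell^\perp=1-P_\ell$. Fix a closed positive current $T$; constants may depend on it.

Let $X$ be a vector field on $M$ with flow $\varphi_t$. Wirtinger's inequality $F(d\varphi_t\,\ell)\leq|d\varphi_t\,\ell|$ is an equality at $t=0$. Differentiating it gives $(L_XF)(\ell)={\rm div}_\ell X$. Since $T$ is closed, $\int{\rm div}_\ell X\,d\lambda=T(\iota_XdF)$, and $(\iota_XdF)(\ell)=0$ when $X\in\ell$. Adding the contribution of the second fundamental form of $M$, we obtain for all vector fields $X$ on $\R^N$
\begin{equation}\label{variation}
\int{\rm div}_\ell X\,d\lambda=-\int\langle H(\ell),X\rangle\,d\lambda ,
\end{equation}
where $H:\mathbb P\to\R^N$ is continuous and $H(\ell)\perp\ell$.

So $\lambda$ is a varifold with bounded mean curvature, and the monotonicity formula applies (\cite[5.1]{Al}, \cite[Sections 17 and 40]{Si}). The density $\theta(x)=\lim_{r\to0}\mu(B_r(x))/\pi r^2$ exists at every point, and uniformly in $x$,
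\begin{equation}\label{mono}
\mu(B_r(x))\leq Cr^2,\qquad \int_{B_1(x)}\frac{|P_{\ell'}^\perp(x-y)|^2}{|x-y|^4}\,d\lambda(y,\ell')\leq C .
\end{equation}
Moreover $|P_\ell-P_{\ell'}|\leq C(|\ell-\tau\ell'|+d)$. So Lemma \ref{thom}, with $T'=T$ and with $4r$ in place of $r$, gives
\begin{equation}\label{angle}
\iint_{|x-y|<r}|P_\ell-P_{\ell'}|^2\,d\lambda\,d\lambda\leq Cr^4 .
\end{equation}
The next lemma follows the proof of the splitting theorem in \cite{O}, which treats the indicator function of $\{\theta>0\}$.

\begin{lemma}\label{renorm}
For every bounded Borel function $\gamma$, the current $\gamma(\theta)\,T$ is closed.
\end{lemma}

\begin{proof}
By bounded convergence and the monotone class theorem, we may assume that $\gamma$ is smooth. Let $\phi$ be smooth and supported in $[0,1)$, with $\int_{\R^2}\phi(|v|^2)\,dv=1$. Write $z=x-y$ and put
$$\theta_r(x)=r^{-2}\int\phi(|z|^2/r^2)\,d\mu(y).$$
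These functions are smooth and uniformly bounded, and they converge to $\theta$ pointwise. For any 1-form $\beta$,
$$T(\gamma(\theta_r)\,d\beta)=-T(\gamma'(\theta_r)\,d\theta_r\wedge\beta).$$
It therefore suffices to show that $I_r=\int|P_\ell\nabla\theta_r|\,d\lambda$ tends to $0$.

We have $\nabla\theta_r(x)=2r^{-4}\int\phi'\,z\,d\lambda(y,\ell')$. Split $z=P_{\ell'}z+P_{\ell'}^\perp z$, and apply (\ref{variation}) to the vector fields $y\mapsto\phi(|z|^2/r^2)\,e$ with $e$ constant. This gives
$$\nabla\theta_r(x)=\int\Big(r^{-2}\phi\,H(\ell')+2r^{-4}\phi'\,P_{\ell'}^\perp z\Big)\,d\lambda(y,\ell').$$
The integrand is orthogonal to $\ell'$, so applying $P_\ell$ to it is the same as applying $P_\ell-P_{\ell'}$. By the Cauchy--Schwarz inequality and (\ref{angle}),
$$I_r^2\leq C\iint_{|z|<r}\Big(1+\frac{|P_{\ell'}^\perp z|^2}{|z|^4}\Big)\,d\lambda(y,\ell')\,d\mu(x).$$
By (\ref{mono}), the inner integral is bounded and tends to $0$ for each $x$. Dominated convergence completes the proof.
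\end{proof}

\begin{prop}\label{siu}
Every closed positive current can be written as
$$T=\sum_i t_i\,C_i+R,$$
where the $C_i$ are at most countably many distinct curves, $t_i>0$, the series converges in mass, and $R$ is a closed positive current with $[R]\in\cM_J$.
\end{prop}

\begin{proof}
For $t>0$, the positive current $T_t={\bf 1}_{\{\theta\geq t\}}\theta^{-1}T$ is closed by Lemma \ref{renorm}. By the differentiation theorem for Radon measures, its density is $1$ almost everywhere with respect to its mass. It satisfies (\ref{variation}). Allard's rectifiability theorem (\cite[5.5]{Al}, \cite[Section 42]{Si}) then shows that $T_t$ is an integral cycle of multiplicity one, whose tangent planes are positively oriented complex lines.

Such a cycle is a smooth $J$-holomorphic surface away from finitely many points. This is the theorem of Rivi\`ere and Tian \cite{RT}, whose hypothesis of local compatibility always holds in dimension 4 \cite{Le}; see also \cite{DSS}. Thus $T_t$ is a $J$-holomorphic subvariety in the sense of \cite{T2}, that is, a finite sum of curves. Since $\theta T_t$ is closed as well, $\theta$ is almost everywhere constant on each of these curves. Letting $t\to0$, we get ${\bf 1}_{\{\theta>0\}}T=\sum t_iC_i$.

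The remainder $R={\bf 1}_{\{\theta=0\}}T$ is closed. Let $\mu_R$ be its mass measure and let $T'$ be any closed positive current. Divide $\R^N$ into cubes $Q$ of side $r$. Then
$$(\mu_R\times\mu')\{d<r\}\leq3^N\Big(\sum_Q\mu_R(Q)^2\Big)^{1/2}\Big(\sum_Q\mu'(Q)^2\Big)^{1/2}.$$
The second sum is $O(r^2)$ by (\ref{mono}). The first is at most $\int\mu(B_{2\sqrt Nr}(x))\,d\mu_R(x)$, which is $o(r^2)$ because $\theta=0$ almost everywhere for $\mu_R$. Letting $r\to0$ in Lemma \ref{thom} gives $[R]\cdot[T']\geq0$.
\end{proof}

We deduce a weak form of the Zariski decomposition. The use of a maximal element is as in \cite{Ba}.

\begin{lemma}\label{zariski}
For every $z\in\cN_J$ there is $y\in\cM_J$ with $z-y\in\cN_J$ and $y^2\geq z^2$.
\end{lemma}

\begin{proof}
Let $y$ maximize $y^2$ on the compact set $\{y\in\cN_J\mid z-y\in\cN_J\}$. Suppose that $y\cdot[T']<0$ for some closed positive current $T'$. Proposition \ref{siu}, applied to $T'$, gives a curve $C$ with $y\cdot C<0$. Now decompose a closed positive current in the class $y$. Its remainder is nef, and distinct curves intersect non-negatively, so $C$ occurs in it with a positive coefficient. Hence $y-tC$ belongs to our compact set for small $t>0$. But $(y-tC)^2>y^2$ for small $t>0$, a contradiction.
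\end{proof}

\subsection{Minimizing the volume}

We need to know that $\cM_J$ contains a class of positive square. This follows from \cite{O}, but there is also a short direct argument.

\begin{lemma}\label{nonempty}
The cones $\cK_J^t$ and $\cN_J$ intersect.
\end{lemma}

\begin{proof}
Suppose not. Inside $H_J^+$, separate $\cN_J$ from the non-empty open convex cone $\cK'=\cK_J^t\cap H_J^+$. We get $z\neq0$ in $H_J^+$ which is non-negative on $\cK'$ and non-positive on $\cN_J$. By (\ref{duality}), the first property means that $z\in\cN_J$. The second then gives $z^2\leq0$. It also gives $tb-z\in\cK'$ for $b\in\cK'$ and $t>0$. Symplectic classes have positive square, so
$$0<z^2-2t\,b\cdot z+t^2b^2 .$$
Since $b\cdot z>0$, this is false for small $t$.
\end{proof}

The remaining step is linear algebra. For a definite form it is a version of Jung's inequality. The reduction of the number of points is the argument of Motzkin and Straus \cite{MSt}.

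\begin{lemma}\label{jung}
Let $E$ be a finite dimensional real vector space with a symmetric bilinear form of positive index $p$. Let $\cM\subset E$ be a closed convex cone which contains a vector of positive square, and suppose that $z\cdot z'\geq0$ for all $z,z'\in\cM$. Let $b\in E$ have positive square and be positive on $\cM\setminus\{0\}$. Then for every $V>0$ there is $x\in\cM$ such that $(b+x)^2=b^2+V$ and
$$V\,z^2<p\,\big((b+x)\cdot z\big)^2\qquad\mbox{for all }z\in\cM\setminus\{0\}.$$
\end{lemma}

\begin{proof}
Let $Y$ be the convex hull of $S=\{z\in\cM\mid z^2=1\}$. For $\rho>0$ and $y\in\cM$ put
$$f_\rho(y)=(b+\rho y)^2-b^2=2\rho\,b\cdot y+\rho^2y^2 .$$

We first show that $f_\rho$ attains its infimum on $Y$. Write the terms of a minimizing sequence as $y_n=\sum_{i=0}^{\dim E}t_{i,n}z_{i,n}$, with $z_{i,n}\in S$ and convex weights $t_{i,n}$. The numbers $b\cdot y_n$ are bounded, hence so are the vectors $t_{i,n}z_{i,n}$. Pass to a subsequence on which these vectors and the weights converge. The terms whose weights have a positive limit converge to an element $y\in Y$, and the other terms to an element $w\in\cM$. Since $f_\rho(y)\leq f_\rho(y+w)$, the point $y$ is a minimizer.

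Call the minimum $v(\rho)$. For $\rho'\geq\rho$ we have
$$(\rho'/\rho)\,v(\rho)\leq v(\rho')\leq(\rho'/\rho)^2\,v(\rho),$$
and $v(\rho)>0$. So $v$ is continuous and takes every positive value. Fix $\rho$ with $v(\rho)=V$.

Among the minimizers, choose $y=\sum_{i=1}^mt_iz_i$, with $z_i\in S$, $t_i>0$ and $\sum t_i=1$, for which $m$ is least. Put $x=\rho y$ and $a=b+x$. Let $(s_1,\dots,s_m)\neq0$ have sum zero, and let $u=\sum s_iz_i$. Then $y+tu\in Y$ for small $|t|$, and
$$f_\rho(y+tu)=V+2t\rho\,a\cdot u+t^2\rho^2u^2 .$$
Hence $a\cdot u=0$ and $u^2\geq0$. If $u^2=0$, we could increase $t$ until one of the weights vanishes without changing $f_\rho$, contrary to the choice of $m$. So the vectors $u$ form a positive definite subspace of dimension $m-1$, orthogonal to $a$. As $a^2>0$, it follows that $m\leq p$. Since $z_i\cdot z_j\geq0$,
$$y^2\geq\sum t_i^2\geq\frac1m\geq\frac1p .$$

For any $z\in S$, moving $y$ towards $z$ does not decrease $f_\rho$. This gives $a\cdot z\geq a\cdot y>0$. Finally,
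$$(a\cdot y)^2=(b\cdot y+\rho y^2)^2=(b\cdot y)^2+Vy^2>\frac Vp .$$
By homogeneity, this proves the inequality when $z^2>0$. When $z^2=0$, it holds because $a\cdot z>0$.
\end{proof}

\vspace{0.2cm}

{\it Proof of Theorem \ref{main}.} Let $b$ be the $H_J^+$-component of $a_0$. It is a taming class, so $b^2>0$ and $b$ is positive on $\cN_J\setminus\{0\}$. The elements of $\cM_J$ pair non-negatively with each other by definition, and one of them has positive square by Lemma \ref{nonempty}. Apply Lemma \ref{jung} with $E=H_J^+$ and $\cM=\cM_J$, and put $a=a_0+x$. Then $a\in\cK_J^t$ by (\ref{duality}). The classes $a$ and $b+x$ have the same pairing with $H_J^+$, and $a^2=a_0^2+V$.

Let $z\in\cN_J\setminus\{0\}$. If $z^2\leq0$, then (\ref{ineq}) is clear. Otherwise take $y$ from Lemma \ref{zariski}. Then $y\neq0$ and $0<a\cdot y\leq a\cdot z$, so
$$V\,z^2\leq V\,y^2<p\,(a\cdot y)^2\leq p\,(a\cdot z)^2 .\qquad\Box$$

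\section{Symplectic forms obtained by inflation}

We call $M$ {\it rational or ruled} if it is a blow-up, possibly trivial, of $\mathbb{CP}^2$ or of an $S^2$-bundle over a surface. Such manifolds have $b^+=1$. Let $B(c)\subset\mathbb C^2$ be the closed ball of capacity $c$. Its volume is $c^2/2$, and $\Vol(M,\omega)=[\omega]^2/2$.

\subsection{A general packing estimate}

\begin{theorem}\label{packing}
Let $(M,\omega)$ be a symplectic 4-manifold which is not rational or ruled, let $J$ be tamed by $\omega$, and let $\lambda>1$. There is a symplectic form $\omega'$ taming $J$, with $\Vol(M,\omega')=\lambda\Vol(M,\omega)$, such that every finite disjoint union of balls of total volume at most
$$\frac{\lambda-1}{b^+-h_J^-}\,\Vol(M,\omega)$$
embeds symplectically in $(M,\omega')$.
\end{theorem}

The forms $\omega$ and $\omega'$ tame the same $J$, so the segment between them is a symplectic deformation. The link between Theorem \ref{main} and packings is the following lemma.

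\begin{lemma}\label{criterion}
Suppose that $M$ is not rational or ruled, that $\omega'$ tames $J$, and put $a=[\omega']$. Let $c_1,\dots,c_k>0$ satisfy
\begin{equation}\label{crit}
\Big(\sum c_i^2\Big)\,z^2<(a\cdot z)^2\qquad\mbox{for all }z\in\cN_J\setminus\{0\}.
\end{equation}
Then $B(c_1)\sqcup\dots\sqcup B(c_k)$ embeds symplectically in $(M,\omega')$.
\end{lemma}

\begin{proof}
Condition (\ref{crit}) is open in $J$ for the $C^0$ topology. Indeed, suppose that $J_n\to J$ and that $T_n$ are closed $J_n$-positive currents with $a\cdot[T_n]=1$. Their masses are bounded, so a subsequence converges to a closed $J$-positive current $T$ with $a\cdot[T]=1$. If every $[T_n]$ violated (\ref{crit}), so would $[T]$.

We may therefore assume that $J$ is constant in coordinate balls around $k$ distinct points, and generic outside smaller closed balls. Let $(\tilde M,\tilde J)$ be the complex blow-up at these points, with exceptional curves $E_i$. We use two facts from \cite[Proposition 2.1.C and Section 5]{MP}. First, $\tilde J$ is tamed. Second, the required embedding exists if
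$$\tilde a=a-\sum c_iE_i$$
is the class of a symplectic form taming $\tilde J$. By (\ref{duality}) and Proposition \ref{siu}, it is enough to check that $\tilde a\cdot\tilde z>0$ in two cases: when $\tilde z\in\cN_{\tilde J}$ is non-zero with $\tilde z^2\geq0$, and when $\tilde z$ is the class of a curve of negative square. In both cases write $\tilde z=z-\sum\nu_iE_i$. The blow-down map is pseudoholomorphic, so $z\in\cN_J$.

If $\tilde z^2\geq0$, then $\sum\nu_i^2\leq z^2$, and in particular $z\neq0$. By (\ref{crit}),
$$\tilde a\cdot\tilde z=a\cdot z-\sum c_i\nu_i\geq a\cdot z-\Big(\sum c_i^2\Big)^{1/2}(z^2)^{1/2}>0 .$$

Now let $C$ be a curve of negative square. If $C=E_i$, then $\tilde a\cdot C=c_i>0$. Otherwise $C$ meets the region where $\tilde J$ is generic, so it is regular \cite[Chapter 3]{MS}. Let $h$ be its geometric genus and $\tilde K$ the canonical class of $\tilde M$. The dimension formula and the adjunction inequality read
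$$h-1-\tilde K\cdot C\geq0,\qquad C^2+\tilde K\cdot C\geq2h-2 .$$
Hence $C^2\geq h-1$, and $C$ is an exceptional sphere. We have $\nu_i=C\cdot E_i\geq0$, and the image of $C$ in $M$ is a simple $J$-holomorphic sphere with first Chern number $1+\sum\nu_i$. If this number were at least $2$, then $M$ would be rational or ruled by McDuff's theorem \cite{M1}. So all the $\nu_i$ vanish, and $\tilde a\cdot C=a\cdot z>0$.
\end{proof}

\vspace{0.2cm}

{\it Proof of Theorem \ref{packing}.} Apply Theorem \ref{main} with $a_0=[\omega]$ and $V=(\lambda-1)[\omega]^2$. Let $\omega'$ be a taming form in the resulting class $a$. The bound on the total volume of the balls says that $\sum c_i^2\leq V/p$. So (\ref{ineq}) implies (\ref{crit}), and Lemma \ref{criterion} applies. $\Box$

\vspace{0.2cm}

\noindent Taking $\lambda=b^++1$, and then $\lambda$ large, we obtain:

\begin{cor}\label{cor}
Let $(M,\omega)$ be a symplectic 4-manifold which is not rational or ruled.

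(i) There is a deformation equivalent form, of volume $(b^++1)\Vol(M,\omega)$, which admits every ball packing of total volume at most $\Vol(M,\omega)$.

(ii) For every $\kappa<1/b^+$ there is a deformation equivalent form which admits every ball packing that fills at most the fraction $\kappa$ of its volume.
\end{cor}

\begin{remark}
If $b^+=1$, no deformation is needed. In that case (\ref{hodge}) holds for every taming form, and Lemma \ref{criterion} shows, without Seiberg--Witten theory, that volume is the only obstruction to packing a manifold which is not rational or ruled (compare \cite{Bi, M2}).
\end{remark}

\subsection{McDuff's question}

By (\ref{duality}), every class in $\cM_J$ is a limit of taming classes. The canonical class in Question \ref{mcduff} lies in $\cM_J$, for any $J$ which makes the given surface holomorphic, and it has positive square. We show that such a class need not contain any symplectic form.

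\begin{theorem}\label{canonical}
There is a minimal symplectic 4-manifold $M$ with $b^+>1$ whose canonical class $K$ is represented by a connected embedded symplectic surface of positive square, and such that $K$ is not the class of a symplectic form.
\end{theorem}

\begin{proof}
Let $X=\Sigma\times\Sigma'$ be a product of two surfaces of genus 2, with a product form. Its canonical class is $K_0=2[\Sigma\times pt]+2[pt\times\Sigma']$, and $K_0^2=8$. Choose non-separating simple closed curves $\gamma\subset\Sigma$ and $\gamma'\subset\Sigma'$. The torus $L=\gamma\times\gamma'$ is Lagrangian and homologically essential, with $L^2=K_0\cdot L=0$.

Let $\gamma''$ be a parallel copy of $\gamma'$, disjoint from it. Choose a map $f:\Sigma\to\gamma''$ which is constant outside an annulus around $\gamma$ and winds twice around $\gamma''$ across this annulus. Since $f$ has rank at most one, its graph is symplectic. For the appropriate direction of winding, the graph has class $[\Sigma\times pt]+2L$. Add to it one surface $\Sigma\times\{q'\}$ with $q'\notin\gamma'\cup\gamma''$, and two surfaces $\{q\}\times\Sigma'$ with $q$ outside the annulus. Smoothing the four orthogonal intersection points gives a connected embedded symplectic surface $C$, disjoint from $L$, in the class $K_0+2L$.

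Let $M$ be obtained from $X$ by knot surgery along $L$ with the trefoil \cite{FS}. This does not change the homology or the intersection form. A small perturbation of the product form makes $L$ symplectic, with either orientation, and keeps $C$ symplectic \cite[Lemma 1.6]{G}. The trefoil is fibered of genus one, so $M$ is a symplectic sum of $X$ with a torus bundle over a torus \cite{G, FS}. For the reversed orientation of $L$, we use the negative of the form on the torus bundle and the same gluing map. Thus the one smooth manifold $M$ carries two symplectic forms, with canonical classes
$$K=K_0+2L\qquad\mbox{and}\qquad K_0-2L .$$
The surface $C$ is symplectic for the first form. It represents $K$, and $C^2=8$. For an almost complex structure making $C$ holomorphic, $K$ pairs non-negatively with all curves, so $M$ is minimal.

Suppose that $K$ is the class of a symplectic form, with canonical class $K'$. By Taubes' theorems \cite{T1}, the classes $K'$ and $K_0\pm2L$ are Seiberg--Witten basic classes. Moreover, every basic class $\kappa$ satisfies $\kappa\cdot K\leq K'\cdot K$, with equality only if $\kappa=K'$. The adjunction inequality \cite{KM}, applied to $C$, gives $K'\cdot K\leq K^2=8$. But $(K_0\pm2L)\cdot K=8$. Hence both $K_0+2L$ and $K_0-2L$ equal $K'$, which is impossible since $L\neq0$ in real homology.
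\end{proof}

The factor $p$ in Lemma \ref{jung} is optimal, as one sees from the positive orthant in Euclidean $\R^p$ by letting $V\to\infty$. We do not know whether it is optimal for the cones that come from almost complex structures.

\begin{question}
Given a symplectic 4-manifold and $\varepsilon>0$, is there a deformation equivalent form $\omega'$, taming some $J$, such that $[\omega']^2z^2\leq(1+\varepsilon)([\omega']\cdot z)^2$ for all $z\in\cN_J$?
\end{question}

By Lemma \ref{criterion}, a positive answer would give Corollary \ref{cor} (ii) for every $\kappa<1$.

\begin{thebibliography}{99}

\bibitem{Al} W. Allard, \textit{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{Ba} T. Bauer, \textit{A simple proof for the existence of Zariski decompositions on surfaces}, J. Algebraic Geom. 18 (2009), 789--793.

\bibitem{BGV} N. Berline, E. Getzler, M. Vergne, \textit{Heat kernels and Dirac operators}, Springer, 1992.

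\bibitem{Bi} P. Biran, \textit{Symplectic packing in dimension 4}, Geom. Funct. Anal. 7 (1997), 420--437.

\bibitem{BHO} O. Buse, R. Hind, E. Opshtein, \textit{Packing stability for symplectic 4-manifolds}, Trans. Amer. Math. Soc. 368 (2016), 8209--8222.

\bibitem{DSS} C. De Lellis, E. Spadaro, L. Spolaor, \textit{Regularity theory for 2-dimensional almost minimal currents III: blowup}, J. Differential Geom. 116 (2020), 125--185.

\bibitem{D} S. K. Donaldson, \textit{Two-forms on four-manifolds and elliptic equations}, Inspired by S. S. Chern, Nankai Tracts Math. 11, World Sci. Publ., 2006, 153--172.

\bibitem{Dr} T. Dr\u{a}ghici, \textit{The K\"ahler cone versus the symplectic cone}, Bull. Math. Soc. Sci. Math. Roumanie 42 (1999), 41--49.

\bibitem{DLZ} T. Dr\u{a}ghici, T.-J. Li, W. Zhang, \textit{Symplectic forms and cohomology decomposition of almost complex 4-manifolds}, Int. Math. Res. Not. (2010), no. 1, 1--17.

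\bibitem{EV} M. Entov, M. Verbitsky, \textit{Unobstructed symplectic packing for tori and hyper-K\"ahler manifolds}, J. Topol. Anal. 8 (2016), 589--626.

\bibitem{FS} R. Fintushel, R. Stern, \textit{Knots, links, and 4-manifolds}, Invent. Math. 134 (1998), 363--400.

\bibitem{G} R. Gompf, \textit{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995), 527--595.

\bibitem{KM} P. Kronheimer, T. Mrowka, \textit{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1 (1994), 797--808.

\bibitem{LMS} J. Latschev, D. McDuff, F. Schlenk, \textit{The Gromov width of 4-dimensional tori}, Geom. Topol. 17 (2013), 2813--2853.

\bibitem{Le} M. Lejmi, \textit{Strictly nearly K\"ahler 6-manifolds are not compatible with symplectic forms}, C. R. Math. Acad. Sci. Paris 343 (2006), 759--762.

\bibitem{Li} T.-J. Li, \textit{The space of symplectic structures on closed 4-manifolds}, arXiv:0805.2931.

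\bibitem{LZ} T.-J. Li, W. Zhang, \textit{Comparing tamed and compatible symplectic cones and cohomological properties of almost complex manifolds}, Comm. Anal. Geom. 17 (2009), 651--683.

\bibitem{M1} D. McDuff, \textit{Immersed spheres in symplectic 4-manifolds}, Ann. Inst. Fourier 42 (1992), 369--392.

\bibitem{M2} D. McDuff, \textit{From symplectic deformation to isotopy}, Topics in symplectic 4-manifolds, Int. Press, 1998, 85--99, arXiv:dg-ga/9606004.

\bibitem{MP} D. McDuff, L. Polterovich, \textit{Symplectic packings and algebraic geometry}, Invent. Math. 115 (1994), 405--434.

\bibitem{MS} D. McDuff, D. Salamon, \textit{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{MSt} T. Motzkin, E. Straus, \textit{Maxima for graphs and a new proof of a theorem of Tur\'an}, Canad. J. Math. 17 (1965), 533--540.

\bibitem{O} OpenAI, \textit{Taming implies compatibility on four-manifolds}, preprint, September 23, 2026, github.com/openai/math.

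\bibitem{RT} T. Rivi\`ere, G. Tian, \textit{The singular set of 1-1 integral currents}, Ann. of Math. 169 (2009), 741--794.

\bibitem{Si} L. Simon, \textit{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

\bibitem{Su} D. Sullivan, \textit{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976), 225--255.

\bibitem{TWZZ} Q. Tan, H. Wang, J. Zhou, P. Zhu, \textit{On tamed almost complex four manifolds}, arXiv:1712.02948.

\bibitem{T1} C. H. Taubes, \textit{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822; \textit{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995), 9--13.

\bibitem{T2} C. H. Taubes, \textit{Tamed to compatible: symplectic forms via moduli space integration}, J. Symplectic Geom. 9 (2011), 161--250.

\end{thebibliography}
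\end{document}
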